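\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Aq}{\mathcal A}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\QD}{\mathrm{QD}}
\title{Universal amplitude ratios\\for Schramm--Loewner loops and chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Conformal field theory predicts exact linear relations between the mean area
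and the mean-square sizes of long critical curves. We prove them for SLE in its
natural parametrization. For $0<\kappa<8$, the mean area of an SLE$_\kappa$
loop of fixed length is $\pi(8+\kappa)/(8+2\kappa)$ times its mean-square radius
of gyration. This is Cardy's formula, whose value for the self-avoiding loop is
$4\pi/5$. For whole-plane SLE$_\kappa$ with $\kappa\leq4$ we prove the relation
of Cardy, Saleur, Caracciolo, Pelissetto and Sokal. Both results rest on an
integration by parts along special conformal flows on curves of unit length.
The area is then evaluated by Liouville quantum gravity. The integration by
parts holds in every dimension and gives an amplitude relation for any
M\"obius covariant chain with finite moments.
\end{abstract}

\section{Introduction}

We ask how the mean area and the mean-square sizes of a critical planar curve
of given length are related. Cardy and Saleur \cite{CS} used the $c$-theorem
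to predict one such relation for the self-avoiding walk. Its corrected form is
due to Caracciolo, Pelissetto and Sokal \cite{CPS}. Cardy \cite{Cardy1} then
predicted that the mean area of a long self-avoiding polygon is $4\pi/5$ times
its mean-square radius of gyration. In \cite{Cardy2} he extended the formula to
other critical loops, including Ising and percolation cluster boundaries. The
expected scaling limits of these curves are SLEs \cite{LSW}, with Minkowski
content \cite{LR} in place of the number of steps. We prove the predictions for
these continuum curves. Convergence of the lattice models is not addressed.

The difficulty lies in the constraint on the length. Fixing it destroys
conformal invariance, and the physical derivations pass through the stress
tensor of a massive field theory. To our knowledge, neither prediction has been
proved for SLE$_\kappa$ at any $\kappa>0$. The closest rigorous result is that
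of Garban and Trujillo Ferreras \cite{GT}, who used SLE$_{8/3}$ to show that a
filled Brownian loop of unit duration has mean area $\pi/5$. We recover it in
Remark~\ref{rem:brownian}.

Our method has parallels with Cai's construction of a diffusion on SLE weldings
\cite{Cai}. There the law is differentiated along a family of flows,
logarithmic cutoffs of vanishing energy handle the lack of compactness, and
exact identities come from integration by parts, with cancellation between
paired real directions. The flows in \cite{Cai} are the non-M\"obius modes
acting on the welding. We apply a similar scheme to the special conformal flows
acting on a curve together with its length measure. At $\kappa=4$ we also use
the uniqueness of Virasoro pairings from \cite{Cai}, which builds on the work
of Baverez and Jego \cite{BJloops,BJwelding}. Our integration by parts can be
viewed as an infinitesimal mass-transport principle in the sense of \cite{BS}.
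For the area we follow the approach of \cite{AHS2,ACSW}, in which SLE
quantities are extracted from exactly solved quantum surfaces.

\subsection{Loops of fixed length}

Fix $0<\kappa<8$ and put $d=1+\kappa/8$. An SLE$_\kappa$ curve carries its
$d$-dimensional Minkowski content measure $m$. Its length, barycenter and
radius of gyration are given by
\begin{equation}\label{eq:sizes}
 L=\int dm,\qquad z=\frac1L\int x\,m(dx),\qquad
 R_g^2=\frac1L\int|x-z|^2\,m(dx).
\end{equation}
The curve is \emph{normalized} if $L=1$ and $z=0$. Every curve can be written
uniquely as $z+s\omega$ with $s>0$ and $\omega$ normalized. In these
coordinates Zhan's loop measure \cite{Zhan} is a multiple of
\begin{equation}\label{eq:loop-product}
 s^{-3}\,ds\,dz\,\nu(d\omega)
\end{equation}
for a probability $\nu$; see Section~\ref{sec:loop-ensemble}. We call $\nu$ the
law of the SLE$_\kappa$ loop of unit length.

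Let $A$ be the area of the set of points around which the loop has nonzero
winding number. For $\kappa\leq4$ this is the area of the bounded complementary
component. Write $\capa$ for the logarithmic capacity of the loop.

\begin{theorem}\label{thm:loop}
For $0<\kappa<8$, the expectation $\E_\nu[\capa^2]$ is finite, and
\begin{equation}\label{eq:two-ratios}
 \E_\nu[R_g^2]=\frac{\E_\nu[\capa^2]}{1+\kappa/8},\qquad
 \E_\nu[A]=\frac{\pi\,\E_\nu[\capa^2]}{1+\kappa/4}.
\end{equation}
Hence
\begin{equation}\label{eq:cardy}
 \frac{\E_\nu[A]}{\E_\nu[R_g^2]}=\frac{\pi(8+\kappa)}{2(4+\kappa)}.
\end{equation}
\end{theorem}

This is the formula of \cite{Cardy2}, whose Coulomb gas coupling is $4/\kappa$.
It gives $4\pi/5$ at $\kappa=8/3$, $11\pi/14$ at $\kappa=3$, $3\pi/4$ at
$\kappa=4$, and $7\pi/10$ at $\kappa=6$.

\subsection{Chains of fixed length}

For a curve with endpoints $x_1,x_2$, set
\[
 R_e^2=|x_1-x_2|^2,\qquad
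 R_m^2=\frac1{2L}\int\bigl(|x-x_1|^2+|x-x_2|^2\bigr)\,m(dx).
\]
Consider a random curve whose endpoints are at distance one. For $p>0$ and
$R\in\{R_g,R_m,R_e\}$, its fixed-length averages are
\begin{equation}\label{eq:average}
 \langle R^2\rangle_p=\frac{\E[L^{-p}\cdot L^{-2/d}R^2]}{\E[L^{-p}]}.
\end{equation}
Thus the curve is weighted by $L^{-p}$ and rescaled to unit length. The
parameter $p$ is the entropic exponent: it corresponds to a lattice model in
which the number of $N$-step chains is $N^{p-1}$ times an exponential. See
\cite{Kennedy} for reweightings of this kind.

\begin{theorem}\label{thm:chain}
Let $0<\kappa\leq4$, $p>0$ and $y=1+pd/2$. For whole-plane SLE$_\kappa$ from
$0$ to $1$, the expectations in \eqref{eq:average} are finite, and
\begin{equation}\label{eq:CSCPS}
 \Bigl(2+\frac dy\Bigr)\langle R_g^2\rangle_p
 -2\langle R_m^2\rangle_p+\frac12\langle R_e^2\rangle_p=0.
\end{equation}
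\end{theorem}

For the self-avoiding walk one takes $\kappa=8/3$ and $p=43/32$. Then
$y=91/48$ and the first coefficient is $246/91$, as predicted in \cite{CPS}.

\subsection{Chains in any dimension}

Fix $n\geq2$ and any $d>0$. A \emph{configuration} $\omega$ in $\R^n$ consists
of a compact set $K$ with at least two points, a nonzero finite measure $m$ on
$K$, and possibly two distinct marked points $x_1,x_2\in K$. An
orientation-preserving M\"obius map $\phi$ with pole outside $K$ acts by moving
$K$ and the marks and by replacing $m$ with $\phi_*(|\phi'|^dm)$. A
\emph{M\"obius covariant chain} is a measurable family of probabilities
$P_{x_1,x_2}$ on configurations marked at $x_1,x_2$, such that each fixed point
other than the marks is almost surely outside $K$ and
$\phi_*P_{x_1,x_2}=P_{\phi(x_1),\phi(x_2)}$.

\begin{theorem}\label{thm:dimension}
Let $p>0$ and $y=(n+pd)/2$. Suppose that a M\"obius covariant chain in $\R^n$
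satisfies
\begin{equation}\label{eq:moment}
 \E\bigl[L^{-p}\bigl(1+L^{-2/d}(\operatorname{diam}K)^2\bigr)\bigr]<\infty
\end{equation}
when its marks are at distance one. Then
\begin{equation}\label{eq:dimension}
 (4y-n+2)\langle R_m^2\rangle_p
 =(4y+2d-2n+4)\langle R_g^2\rangle_p+y\langle R_e^2\rangle_p.
\end{equation}
\end{theorem}

We have not found \eqref{eq:dimension} in the literature for $n\geq3$. M\"obius
covariance of the three-dimensional self-avoiding walk is an open conjecture,
so for that model the relation is a prediction. With the numerical exponents
$1/d\approx0.587597$ and $p\approx1.15695$, the Monte Carlo amplitudes
$0.19514$ for $R_g^2$ and $1.22035$ for $R_e^2$ \cite{Clisby} give $0.58684$
for $R_m^2$. The measured value is $0.58687(12)$.

Section~\ref{sec:response} establishes the integration by parts and proves
Theorem~\ref{thm:dimension}. Section~\ref{sec:chain} verifies its moment
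condition for SLE. Sections~\ref{sec:gyration} and~\ref{sec:area} compare the
radius of gyration and the area with the capacity.
Section~\ref{sec:critical} treats $\kappa=4$ and completes the proof of
Theorem~\ref{thm:loop}.

\section{The M\"obius response}
\label{sec:response}

We compute the response of a normalized configuration to a special conformal
flow, show that divergences have zero mean, and apply this to the midpoint of
a chain.

\subsection{Ensembles and first variations}

An \emph{ensemble} is a $\sigma$-finite measure $\nu$ on normalized
configurations for which the image $\mu$ of
\[
 s^{-n-1}\,ds\,dz\,\nu(d\omega)
 \quad\text{under}\quad(s,z,\omega)\longmapsto z+s\omega
\]
is M\"obius invariant. This includes the requirement that each fixed point lie
outside $K$ for $\mu$-almost every configuration. An ensemble is invariant
under rotations.

For $v\in\R^n$, define the special conformal map and its vector field by
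\[
 \phi_v(x)=\frac{x-|x|^2v}{1-2v\cdot x+|v|^2|x|^2},\qquad
 X_v(x)=2(v\cdot x)x-|x|^2v.
\]
The pole of $\phi_v$ is $v/|v|^2$, its inverse is $\phi_{-v}$, and
$|\phi_v'(x)|$ is the reciprocal of the displayed denominator. The $\phi_v$ are
exactly the M\"obius maps that fix $0$ with derivative $I$ there.

For normalized $\omega$, put $\Delta=\Delta(\omega)=\max_{x\in K}|x|$, and let
$\omega_v$ be the normalization of $\phi_v\omega$. For a function $H$ of
normalized configurations, write
\[
 D_vH(\omega)=\frac d{dt}\Big|_{t=0}H(\omega_{tv}).
\]
If $H$ is $\R^n$-valued, set $\Div H=\sum_je_j\cdot D_{e_j}H$, where $(e_j)$ is
the standard basis.

\begin{lemma}\label{lem:variation}
There is $c_0=c_0(n,d)\in(0,1/4]$ such that, for normalized $\omega$ and
$|v|\leq c_0/\Delta$,
\begin{align}
 L(\phi_v\omega)&=1+O(|v|^2\Delta^2),\qquad
 z(\phi_v\omega)=\xi_v+O(|v|^2\Delta^3),\label{eq:variation}\\
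 \log\Delta(\omega_v)&=\log\Delta(\omega)+O(|v|\Delta),\label{eq:log-radius}
\end{align}
with constants depending only on $n$ and $d$. Here
$\xi_v=\int\{X_v(x)+2d(v\cdot x)x\}\,m(dx)$. Moreover,
\begin{equation}\label{eq:traces}
 \sum_je_j\cdot X_{e_j}(x)=(2-n)|x|^2,\qquad
 \sum_je_j\cdot\xi_{e_j}=(2-n+2d)R_g^2.
\end{equation}
\end{lemma}

\begin{proof}
Uniformly on $K$,
\[
 \phi_v(x)=x+X_v(x)+O(|v|^2\Delta^3),\qquad
 |\phi_v'(x)|^d=1+2d\,v\cdot x+O(|v|^2\Delta^2).
\]
Integrating against $m$ and using $\int x\,dm=0$ gives \eqref{eq:variation}.
In passing from $\omega$ to $\omega_v$, every point of $K$ therefore moves by
$O(|v|\Delta^2)$. This gives \eqref{eq:log-radius} when $c_0$ is small. The
traces follow from the definitions.
\end{proof}

\subsection{Integration by parts with a logarithmic cutoff}

Fix an ensemble $\nu$. Call a measurable $\R^n$-valued function $H$
\emph{admissible} if it commutes with rotations, the map
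$v\mapsto H(\omega_v)$ is differentiable at zero, and there is
$W\in L^1(\nu)$ such that
\begin{equation}\label{eq:admissible}
 \Delta\,|H(\omega_v)|+\frac{|H(\omega_v)-H(\omega)|}{|v|}\leq W(\omega)
 \qquad(0<|v|\leq c_0/\Delta).
\end{equation}

\begin{proposition}\label{prop:ibp}
If $H$ is admissible, then $\int\Div H\,d\nu=0$.
\end{proposition}

\begin{proof}
Fix a unit vector $e$. We show that $\int e\cdot D_eH\,d\nu=0$.

We first express $\phi_{te}$ in the coordinates $(s,z,\omega)$. Comparing
values and derivatives at $x=0$, and then poles, gives
\[
 \phi_{te}(z+sx)=\phi_{te}(z)+s\,\phi_{te}'(z)\,\phi_u(x),\qquad
 u=st\,\frac{e-tz}{|e-tz|^2}.
\]
Write $\phi_{te}'(z)=|\phi_{te}'(z)|\,O_t$ with $O_t$ a rotation. Then
$\phi_{te}(z+s\omega)=z_t+s_tO_t\omega_u$, where
\[
 z_t=\phi_{te}(z)+s\,\phi_{te}'(z)\,z(\phi_u\omega),\qquad
 s_t=s\,|\phi_{te}'(z)|\,L(\phi_u\omega)^{1/d}.
\]
By \eqref{eq:variation}, the derivatives at $t=0$ are
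\begin{equation}\label{eq:coordinate-response}
 \dot u=se,\qquad \dot z=X_e(z)+s^2\xi_e,\qquad
 \dot s=2s\,e\cdot z,\qquad \dot O=2(ze^{\mathsf T}-ez^{\mathsf T}).
\end{equation}

Choose a nonzero smooth $\chi(s,z)\geq0$, even in $z$ and supported in
$\{1\leq s\leq2,\ |z|\leq1\}$. For $N\geq1$ put
\[
 \theta_N(\omega)=1\wedge\Bigl(2-\frac{|\log\Delta(\omega)|}{N}\Bigr)_+,
 \qquad G(z+s\omega)=\chi(s,z)\,e\cdot H(\omega).
\]
Regard $\theta_N$ as a function of $z+s\omega$. On its support $\Delta$ is
bounded above and below, so $\theta_NG\in L^1(\mu)$ by \eqref{eq:admissible}.
Apply the formulas above to $\phi_{-te}$ on the support of $\theta_NG$. They
show that, for fixed $N$ and small $t$, both $\theta_NG$ and
$(\theta_NG)\circ\phi_{te}$ vanish outside
\[
 E_N=\{1/2\leq s\leq3,\ |z|\leq2,\ |\log\Delta|\leq2N+1\}.
\]
Invariance of $\mu$ therefore gives
\begin{equation}\label{eq:difference}
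 0=\int_{E_N}\theta_N\,\frac{G\circ\phi_{te}-G}{t}\,d\mu
 +\int_{E_N}(G\circ\phi_{te})\,\frac{\theta_N\circ\phi_{te}-\theta_N}{t}\,d\mu.
\end{equation}

By \eqref{eq:log-radius}, the last difference quotient is at most $C\Delta/N$,
with $C$ independent of $N$. By \eqref{eq:admissible}, the second integral is
then at most $C\|W\|_{L^1(\nu)}/N$ in absolute value. The first integrand is
bounded by $C_NW$, and as $t\to0$ it converges to
\[
 \theta_N\bigl\{(\dot z\cdot\nabla_z\chi+\dot s\,\partial_s\chi)\,e\cdot H
 +\chi\,e\cdot\dot OH+s\chi\,e\cdot D_eH\bigr\}.
\]
By \eqref{eq:coordinate-response}, every term except the last is odd in $z$ and
integrates to zero. Hence
\[
 \Bigl|\int\theta_N\,e\cdot D_eH\,d\nu\Bigr|\leq\frac CN\|W\|_{L^1(\nu)}.
\]
Since $|D_eH|\leq W$, we may let $N\to\infty$.
\end{proof}

\subsection{Final proof of Theorem~\ref{thm:dimension}}

The identity $|\phi(x_1)-\phi(x_2)|^2=|\phi'(x_1)||\phi'(x_2)||x_1-x_2|^2$
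shows that
\[
 \mu=\iint|x_1-x_2|^{-2n}P_{x_1,x_2}\,dx_1\,dx_2
\]
is M\"obius invariant. Write $x_2-x_1=re$ with $|e|=1$. A sample of $\mu$ is
$x_1+r\omega'$, where $(x_1,r,e,\omega')$ has measure
$dx_1\,r^{-n-1}dr\,de\,P_{0,e}(d\omega')$. Its scale is
$s=rL(\omega')^{1/d}$. Thus $\mu$ comes from the ensemble $\nu$ obtained by
normalizing $\omega'$ under $L^{n/d}P_{0,e}\,de$. After normalization the
end-to-end distance is $L(\omega')^{-1/d}$. Since $2y-n=pd$, the averages
\eqref{eq:average} are the averages with respect to $R_e^{2y}\nu$, and
\eqref{eq:moment} gives
\[
 \int R_e^{2y}(1+\Delta^2)\,d\nu<\infty.
\]

On normalized configurations put $M=(x_1+x_2)/2$ and $H=R_e^{2y}M$.
Lemma~\ref{lem:variation} and the distance identity above give
\[
 D_vx_i=X_v(x_i)-\xi_v,\qquad D_v\log R_e=2v\cdot M.
\]
They also show that $M$ changes by $O(|v|\Delta^2)$ and $\log R_e$ by
$O(|v|\Delta)$ between $\omega$ and $\omega_v$. Hence $H$ is admissible with
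$W=CR_e^{2y}\Delta^2$. Because the barycenter is zero,
\[
 \tfrac12(|x_1|^2+|x_2|^2)=R_m^2-R_g^2,\qquad
 |M|^2=R_m^2-R_g^2-\tfrac14R_e^2.
\]
By \eqref{eq:traces},
\begin{align*}
 R_e^{-2y}\Div H
 &=4y|M|^2+(2-n)(R_m^2-R_g^2)-(2-n+2d)R_g^2\\
 &=(4y-n+2)R_m^2-(4y+2d-2n+4)R_g^2-yR_e^2.
\end{align*}
Proposition~\ref{prop:ibp} now gives \eqref{eq:dimension}.\qed

\section{Whole-plane SLE}
\label{sec:chain}

Let $0<\kappa\leq4$. We use the following standard facts
\cite{Lawler,LR,MZ,Zhan}. Whole-plane SLE$_\kappa$ between two points is
M\"obius covariant and simple, and it almost surely avoids any other given
point. Given an initial segment up to a stopping time, the remainder is radial
SLE$_\kappa$ in the complement of that segment in the sphere. The content
measure is finite, transforms with the factor $|\phi'|^d$ under conformal maps,
and is positive on every nontrivial subarc. It remains to prove
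\eqref{eq:moment}, which is a lower-tail estimate for $L$.

\subsection{The content of a crossing}

For $\zeta\in\D$ put $T_\zeta(x)=(x-\zeta)/(1-\bar\zeta x)$. For a curve $\eta$
in $\overline\D$, let $E(\zeta,\varepsilon)$ be the event that $T_\zeta(\eta)$
has a subarc of content at most $\varepsilon$ that lies in
$\{1/4\leq|x|\leq1/2\}$ and joins its two boundary circles.

\begin{lemma}\label{lem:crossing}
For radial SLE$_\kappa$ in $\D$ from $1$ to $0$,
\[
 q(\varepsilon):=\sup_{\zeta\in\D}\Prob(E(\zeta,\varepsilon))\longrightarrow0
 \qquad(\varepsilon\downarrow0).
\]
\end{lemma}

\begin{proof}
It suffices to show that $\Prob(E(\zeta_j,\varepsilon_j))\to0$ whenever
$\varepsilon_j\to0$ and $\zeta_j\to\zeta\in\overline\D$.

If $\zeta\in\D$, the relevant subarcs of $\eta$ have diameter bounded below,
and $|T_{\zeta_j}'|$ is bounded below. By compactness of the time interval,
the contents of such subarcs have an almost surely positive infimum. If
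$|\zeta|=1$ and $\zeta\ne1$, the preimages of the annulus shrink to $\zeta$,
which is almost surely not on the curve. The claim follows in both cases.

If $\zeta=1$, these preimages shrink to the starting point. With probability
tending to one, they meet only the part of $\eta$ before it leaves a fixed
small neighbourhood of $1$. The law of this part is absolutely continuous with
respect to that of chordal SLE$_\kappa$ from $1$ to $-1$. It is therefore enough
to treat the chordal curve. Its invariance under the automorphisms of $\D$
fixing $\pm1$ lets us move each $\zeta_j$ to the imaginary axis. Every
subsequential limit then lies in $[-i,i]$, and the arguments for the first two
cases apply.
\end{proof}

\subsection{Final proof of Theorem~\ref{thm:chain}}

Let $\eta$ be whole-plane SLE$_\kappa$ from $0$ to $1$. For $k\in\mathbb Z$,
let $\tau_k$ be the first time at which $\capa(\eta[0,t])=5^k$, with
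$\tau_k=\infty$ if there is none. When $\tau_k<\infty$, let $g_k$ map
$\{|\zeta|>1\}$ conformally onto the complement of $\eta[0,\tau_k]$, fixing
$\infty$.

The set bounded by $g_k(\{|\zeta|=4\})$ has capacity $4\cdot5^k$. Hence, if
$\tau_{k+1}<\infty$, the curve $g_k^{-1}(\eta[\tau_k,\tau_{k+1}])$ crosses
$\{2\leq|\zeta|\leq4\}$. The distortion bound
$|g_k'(\zeta)|\geq5^k(1-|\zeta|^{-2})$ shows that $x\mapsto g_k(1/x)$ has
derivative at least $5^k$ in modulus on $\{1/4\leq|x|\leq1/2\}$. The domain
Markov property and Lemma~\ref{lem:crossing} give, on $\{\tau_k<\infty\}$,
\[
 \Prob\bigl(\tau_{k+1}<\infty,\
 m(\eta[\tau_k,\tau_{k+1}])\leq\varepsilon5^{kd}
 \bigm|\eta[0,\tau_k]\bigr)\leq q(\varepsilon).
\]
Applying this at the indices $k-j,\ldots,k-1$ yields
\[
 \Prob\bigl(\capa(\eta)\geq5^k,\ L\leq\varepsilon5^{(k-j)d}\bigr)
 \leq q(\varepsilon)^j\qquad(j\geq1).
\]
Since $q(\varepsilon)$ can be made arbitrarily small,
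\begin{equation}\label{eq:negative-moments}
 \sup_k\E\bigl[(5^{kd}/L)^r;\ \capa(\eta)\geq5^k\bigr]<\infty\qquad(r>0).
\end{equation}

We have $1\leq\operatorname{diam}\eta\leq4\capa(\eta)$. Splitting according to
$5^k\leq\capa(\eta)<5^{k+1}$ bounds the expectation in \eqref{eq:moment} by
\[
 C\sum_{k\geq-1}5^{-kdp}\,
 \E\bigl[(5^{kd}/L)^p+(5^{kd}/L)^{p+2/d};\ \capa(\eta)\geq5^k\bigr].
\]
This is finite by \eqref{eq:negative-moments}. Theorem~\ref{thm:dimension} with
$n=2$ gives \eqref{eq:CSCPS} after division by $2y$.\qed

\section{The radius of gyration of a loop}
\label{sec:gyration}

A loop has no endpoints. We replace their midpoint by the barycenter of the
equilibrium measure.

\subsection{The loop ensemble}
\label{sec:loop-ensemble}

From now on $n=2$, and $\mu$ is the SLE$_\kappa$ loop measure with
$0<\kappa<8$. By \cite[Theorems~4.1 and~4.2]{Zhan}, $\mu$ is M\"obius invariant
and is carried by loops of zero area with $0<L<\infty$. Moreover,
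\[
 \mu(d\eta)\,m_\eta(dx)=\mu^1_x(d\eta)\,dx,\qquad \mu^1_0\{L>1\}<\infty,
\]
where $\mu^1_x$ is the translate by $x$ of the rooted loop measure $\mu^1_0$.
For a set $B$ of unit area, it follows that
\[
 \int L\,\mathbf 1_{\{z\in B,\ L>1\}}\,d\mu=\mu_0^1\{L>1\}<\infty.
\]
Invariance under translations and dilations then gives
\eqref{eq:loop-product} with a finite measure $\nu$, which we normalize to be a
probability. Thus $\nu$ is an ensemble.

\subsection{The response of the conformal center}

For a connected compact set $K$ with more than one point, write
\[
 g(\zeta)=\capa(K)\,\zeta+b(K)+O(1/\zeta)
\]
for the conformal map from $\{|\zeta|>1\}$ onto the unbounded complementary
component. The point $b(K)$ is the barycenter of the equilibrium measure. In
particular it lies in the convex hull of $K$ and commutes with similarities.

\begin{proposition}\label{prop:gyration}
Let $\nu$ be any planar ensemble of connected configurations, with exponent
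$d$. If $\int\capa^2\,d\nu<\infty$, then
\[
 d\int R_g^2\,d\nu=\int\capa^2\,d\nu.
\]
\end{proposition}

\begin{proof}
Let $\omega$ be normalized. The function $k(t)=1/g^{-1}(1/t)$ is univalent on
$\{|t|<1/\Delta\}$, takes values in $\D$, and satisfies
\[
 k(0)=0,\qquad k'(0)=\capa(K),\qquad \frac{k''(0)}{2k'(0)}=b(K).
\]
In complex notation, $\phi_v(x)=x/(1-tx)$ with $t=\bar v$, so
$1/\phi_v(x)=1/x-t$. Up to a unimodular factor, the function associated with
$\phi_v(K)$ is therefore
\[
 \tau\longmapsto\frac{k(t+\tau)-k(t)}{1-\overline{k(t)}\,k(t+\tau)}.
\]
Consequently,
\begin{equation}\label{eq:center}
 b(\phi_vK)=\frac{k''(t)}{2k'(t)}+\frac{\overline{k(t)}\,k'(t)}{1-|k(t)|^2}.
\end{equation}
On $\{|t|\leq1/(4\Delta)\}$, the first term has derivative $O(\Delta^2)$ by
Koebe's distortion theorem. The second has gradient $O(\Delta^2)$ by Schwarz's
lemma and Cauchy's estimates.

Put $H(\omega)=b(K)$, so that
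\[
 H(\omega_v)=L(\phi_v\omega)^{-1/d}\{b(\phi_vK)-z(\phi_v\omega)\}.
\]
The preceding bounds and \eqref{eq:variation} give \eqref{eq:admissible} with
$W=C\Delta^2$. This is integrable because
$\Delta\leq\operatorname{diam}K\leq4\capa(K)$.

The divergence in $v$ of a complex-valued function is
$2\operatorname{Re}\partial_v=2\operatorname{Re}\partial_{\bar t}$. The first
term in \eqref{eq:center} is holomorphic in $t$, so its contributions from the
two real directions cancel. The second contributes $2|k'(0)|^2$. Together with
\eqref{eq:traces}, this gives
\[
 \Div H=2\capa^2-2dR_g^2.
\]
Proposition~\ref{prop:ibp} completes the proof.
\end{proof}

\section{The mean area}
\label{sec:area}

Let $\nu_0$ be the image of $\capa^2\,\nu$ under
$\omega\mapsto(\omega-b)/\capa$. It is a measure on loops $\eta$ whose exterior
map is $g_\eta(\zeta)=\zeta+O(1/\zeta)$, and
\begin{equation}\label{eq:nu0}
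 |\nu_0|=\E_\nu[\capa^2],\qquad\int A\,d\nu_0=\E_\nu[A].
\end{equation}
For $\kappa\ne4$ we couple $\nu_0$ with a Liouville field. In this coupling $A$
is a conditional mean of quantum area, and the quantum area can be computed by
conformal welding.

\subsection{Liouville inputs}

Fix $\kappa\in(0,8)\setminus\{4\}$ and put
\[
 \gamma=\min(\sqrt\kappa,4/\sqrt\kappa),\qquad\beta=\gamma^2/4\in(0,1),\qquad
 Q=\gamma/2+2/\gamma.
\]
Quantum area and boundary length are the limits of
$\varepsilon^{\gamma^2/2}e^{\gamma\Phi_\varepsilon}$ and
$\varepsilon^{\gamma^2/4}e^{\gamma\Phi_\varepsilon/2}$, with circle and
semicircle averages. Fields are pulled back by
$\psi^*\Phi=\Phi\circ\psi+Q\log|\psi'|$.

Write $|x|_+=\max(1,|x|)$. Let $h$ and $h_\D$ be centered Gaussian fields on
$\C$ and $\D$ with covariances
\[
 \log\frac{|x|_+|x'|_+}{|x-x'|}\qquad\text{and}\qquad
 \log\frac1{|x-x'|\,|1-x\overline{x'}|}.
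\]
The Liouville field $\LF_\C$ is the law of $h-2Q\log|\cdot|_++c$, with $c$
sampled from $e^{-2Qc}dc$. The field $\LF_\D$ is the law of $h_\D+c$, with $c$
sampled from $e^{-Qc}dc$. Let $\QS$ and $\QD$ be the unmarked quantum sphere
and disk, with any fixed choice of embedding. Let $\mathsf G_s$ denote a gamma
variable of shape $s$ and scale one. We use the following results. The values
of the constants $C\in(0,\infty)$ will not matter.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L:embedding} Pulling back $\QS$ by a Haar-distributed M\"obius map
gives $C\,\LF_\C$. Pulling back $\QD$ by a Haar-distributed automorphism of
$\D$ gives $C\,\LF_\D$ \cite[Theorem~1.2]{AHS2}.

\item\label{L:disk} Under $\QD$, the boundary length has law
$C\ell^{-2-1/\beta}d\ell$. Given $\ell$, the area is distributed as
$\ell^2/(4\sin(\pi\beta)\mathsf G_{1/\beta})$ \cite{AG,ARS}. Its mean is
$k_\beta\ell^2$, where
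\[
 k_\beta=\frac{\beta}{4(1-\beta)\sin\pi\beta}.
\]

\item\label{L:simple} If $\kappa<4$, the two complementary components of the
loop under $\QS\otimes\mu$ have a common boundary length with law
$C\ell^{-3-2/\beta}d\ell$. Given $\ell$, they are independent quantum disks
\cite[Theorem~1.1]{AHS1}.

\item\label{L:nonsimple} If $\kappa>4$, the two sides of the loop under
$\QS\otimes\mu$ are generalized quantum disks, with a common generalized length
$t$ of law $Ct^{-3-2\beta}dt$ \cite{ACSW}. Given $t$, the boundary lengths of
the components on the two sides are the jumps of two independent excursions, of
duration $t$, of a spectrally positive $1/\beta$-stable process. Given these
lengths, the components are independent quantum disks. The winding number of
the loop is constant on each side, and its two values differ by one.

\item\label{L:FB} The boundary length $\ell_0$ of $h_\D$ is distributed as
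$2\pi\,\mathsf G_1^{-\beta}/\Gamma(1-\beta)$ \cite{Remy}.
\end{enumerate}

\subsection{The exterior disk}

For a loop $\eta$, let $\lambda_\eta$ be the following measure on conformal maps
$\psi$ from $\D$ onto a complementary component. The point $x=\psi(0)$ has
density $|\psi'(0)|^{-2}$, and the argument of $\psi'(0)$ is uniform. On each
component this is a Haar measure. For $\eta$ sampled from $\nu_0$, put
$\psi_\eta(\zeta)=g_\eta(1/\zeta)$.

\begin{lemma}\label{lem:unfolding}
Let $F(\Phi,\eta,\psi)\geq0$ be invariant under the simultaneous action of
M\"obius maps on the field, the loop, and the target of $\psi$. Then
\[
 \int F\,\lambda_\eta(d\psi)\,\mu(d\eta)\,\QS(d\Phi)
 =C\int F(\Phi,\eta,\psi_\eta)\,\nu_0(d\eta)\,\LF_\C(d\Phi).
\]
\end{lemma}

\begin{proof}
For fixed $x$, let $\eta'$ be the image of $\eta$ under $w\mapsto1/(w-x)$. It
has law $\mu$, and $\capa(\eta')=|\psi'(0)|^{-1}$. Write $\eta'=z+s\omega$. By
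\eqref{eq:loop-product}, $(x,\eta')$ has measure
\[
 C\,dx\,\frac{ds}s\,dz\,\capa(\omega)^2\,\nu(d\omega).
\]
Replace $(s,z)$ by $r=\capa(\eta')$ and $b=b(\eta')$. Given $\omega$, this
turns $s^{-1}ds\,dz$ into $r^{-1}dr\,db$. With a uniform angle $\alpha$, we
have $(\eta,\psi)=(T\eta_0,T\circ\psi_{\eta_0})$, where
\[
 T(w)=x+\frac1{re^{i\alpha}w+b},\qquad \eta_0=e^{-i\alpha}(\eta'-b)/r.
\]
By rotation invariance of $\nu$, the pair $(T,\eta_0)$ has a product measure
whose second factor is $\nu_0$. Write $T(w)=x+\varrho/(w-x')$. In these
coordinates the first factor is $C|\varrho|^{-4}\,dx\,dx'\,d\varrho$, with
planar Lebesgue measure in each variable. This is Haar measure on the M\"obius
group. Finally,
$F(\Phi,T\eta_0,T\circ\psi_{\eta_0})=F(T^*\Phi,\eta_0,\psi_{\eta_0})$, and
\ref{L:embedding} applies.
\end{proof}

Let $O_\eta$ be the set of points of nonzero winding number, and let $\Aq$ be
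its quantum area.

\begin{lemma}\label{lem:exterior}
Under $\nu_0\otimes\LF_\C$, the field $\psi_\eta^*\Phi$ has law
$C\ell^{-1-1/\beta}\LF_\D$, where $\ell$ is its boundary length. The ratio
$Y=\Aq/\ell^2$ is independent of this field, and
\[
 \E Y=\begin{cases}k_\beta,&\kappa<4,\\ \beta k_\beta,&\kappa>4.\end{cases}
\]
For $\kappa<4$, $Y$ has the law of $1/(4\sin(\pi\beta)\mathsf G_{1/\beta})$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:unfolding} to functions of $\psi^*\Phi$ and of the quantum
area of the side opposite to $\psi(\D)$. We must then find the law of a
component chosen by counting measure under $\QS\otimes\mu$, together with the
area of the opposite side.

For $\kappa<4$, \ref{L:disk} and \ref{L:simple} show that the chosen component
has law $C\ell^{-1-1/\beta}\QD$. The other one is a conditionally independent
quantum disk of length $\ell$. The assertions follow from \ref{L:embedding} and
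\ref{L:disk}.

For $\kappa>4$, put $a=1/\beta$. Normalize the stable process by
$\E e^{-\lambda S_t}=e^{t\lambda^a}$, which changes only the constant in
\ref{L:nonsimple}. Its L\'evy measure is $x^{-1-a}dx/\Gamma(-a)$. The density
$f$ of $S_1$ satisfies \cite{Zolotarev}
\[
 \int_0^\infty x^sf(-x)\,dx=\frac{\beta\,\Gamma(1+s)}{\Gamma(1+\beta s)}
 \quad(s>-1),\qquad f(0)=\frac\beta{\Gamma(1-\beta)}.
\]
The excursion of duration one is a cyclic shift of the bridge \cite{Chaumont}.
Its jumps therefore have intensity
\[
 J(dx)=\frac{x^{-1-a}}{\Gamma(-a)}\,\frac{f(-x)}{f(0)}\,dx,
\]
with moments
\[
 J_s:=\int x^sJ(dx)
 =\frac{\Gamma(1-\beta)\,\Gamma(s-a)}{\Gamma(-a)\,\Gamma(\beta s-\beta)}
 \qquad(s>a).
\]
The chosen component has length $\ell=t^\beta x$, where $(t,x)$ has measure
$Ct^{-3-2\beta}dt\,J(dx)$. In the variables $(\ell,x)$ this becomes
\[
 C\,\ell^{-3-2a}\,d\ell\;x^{2a+2}J(dx).
\]
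The chosen component again has law $C\ell^{-1-1/\beta}\QD$, and it is
independent of $x$. The opposite side has area $(\ell/x)^2$ times an
independent variable of mean $k_\beta J_2$. Hence $Y$ is independent of the
chosen component, and
\[
 \frac{\E Y}{k_\beta}=J_2\,\frac{J_{2a}}{J_{2a+2}}
 =\frac{a(a-1)\Gamma(1-\beta)}{\Gamma(\beta)}\cdot
 \frac{\Gamma(a)\,\Gamma(2+\beta)}{\Gamma(a+2)\,\Gamma(2-\beta)}
 =\frac{(a-1)(1+\beta)\beta}{(a+1)(1-\beta)}=\beta.\qedhere
\]
\end{proof}

\subsection{The zero mode}

\begin{proposition}\label{prop:area}
For $\kappa\in(0,8)\setminus\{4\}$, the measure $\nu_0$ is finite, and
\[
 \frac1{|\nu_0|}\int A\,d\nu_0=\frac{\pi}{1+\kappa/4}.
\]
\end{proposition}

\begin{proof}
Fix $\eta$ of capacity one. Let $\sigma$ be its equilibrium measure, and put
\[
 U(x)=\int\log|x-w|\,\sigma(dw),\qquad I=\int\log|w|_+\,\sigma(dw).
\]
The function $U$ vanishes outside the unbounded component. Hence $(h,\sigma)$
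has variance $2I$, and its covariance with $h(x)$ is $\log|x|_++I-U(x)$.

We use $c=(\Phi,\sigma)$ as the zero mode of $\LF_\C$. After this change of
variable, the original weight becomes
\[
 \exp\{2Q(h,\sigma)-4Q^2I\}\,e^{-2Qc}\,dc.
\]
The first factor is a Girsanov density of mean one. Thus, for every $\eta$,
\begin{equation}\label{eq:zero-mode}
 \Phi=h_\sigma-2QU+c,
\end{equation}
where $c$ has measure $e^{-2Qc}dc$ and $h_\sigma$ is an independent field with
the law of $h-(h,\sigma)$. On $O_\eta$ we have $U=0$, and the covariance of
$h_\sigma$ is exactly $-\log|x-x'|$. Setting $\Aq_0=e^{-\gamma c}\Aq$, we obtain
\begin{equation}\label{eq:conditional-area}
 \E[\Aq_0\mid\eta,c]=A(\eta).
\end{equation}

The variable $c$ is also the zero mode of $\psi_\eta^*\Phi$. To see this, let
$\sigma_R$ be the image under $g_\eta$ of the uniform probability on
$\{|\zeta|=R\}$. The mean of $\psi_\eta^*\Phi$ on $\{|\zeta|=1/R\}$ is
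$(\Phi,\sigma_R)+2Q\log R$. By \eqref{eq:zero-mode}, it differs from $c$ by a
centered Gaussian variable of variance $\log R$. Now let $R\downarrow1$.

We next describe the law of $(c,\Aq_0)$ by Lemma~\ref{lem:exterior}. Since
$\ell=e^{\gamma c/2}\ell_0$, the weight in that lemma is
\[
 C\ell^{-1-1/\beta}e^{-Qc}\,dc=C\ell_0^{-1-1/\beta}e^{-2Qc}\,dc,
\]
and $\Aq_0=\ell_0^2Y$. Comparing the two expressions for the mass of
$\{0\leq c\leq1\}$ gives $|\nu_0|=C\,\E[\ell_0^{-1-1/\beta}]$, which is finite
by \ref{L:FB}. The weight $\ell_0^{-1-1/\beta}$ turns $\mathsf G_1$ into
$\mathsf G_{2+\beta}$. Therefore, when $\eta$ has law $\nu_0/|\nu_0|$,
\begin{equation}\label{eq:area-law}
 \Aq_0\stackrel{\mathrm{law}}=
 \frac{4\pi^2}{\Gamma(1-\beta)^2}\,\mathsf G_{2+\beta}^{-2\beta}\,Y,
\end{equation}
with independent factors. By \eqref{eq:conditional-area} and the reflection
formula,
\[
 \frac1{|\nu_0|}\int A\,d\nu_0
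 =\frac{4\pi^2\,\Gamma(2-\beta)}{\Gamma(1-\beta)^2\,\Gamma(2+\beta)}\,\E Y
 =\frac\pi{1+\beta}\cdot\frac{\E Y}{k_\beta}.
\]
For $\kappa<4$ this is $\pi/(1+\beta)$ with $\beta=\kappa/4$. For $\kappa>4$ it
is $\pi\beta/(1+\beta)$ with $\beta=4/\kappa$.
\end{proof}

\section{The critical value}
\label{sec:critical}

We reach $\kappa=4$ as a limit. We first prove that the area converges in law,
and then show that no mass is lost to loops of small area.

\subsection{Continuity of the shape law}

For $0<\kappa\leq4$, the restriction of $\mu$ to loops surrounding $0$ is a
constant times the product of Haar measure on scales and a probability, the
shape law $\nu^\#_\kappa$ \cite{ACSW,BJloops}. We scale its samples to have
capacity one. By \eqref{eq:loop-product}, $\nu_\kappa^\#$ is proportional to
the law of $\eta-w$ under $\nu_0(d\eta)\mathbf 1_{O_\eta}(w)\,dw$. In
particular $\int A\,d\nu_0<\infty$, and
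\begin{equation}\label{eq:shape}
 \int\frac{\varphi(A)}A\,d\nu_\kappa^\#
 =\frac{\int\varphi(A)\,d\nu_0}{\int A\,d\nu_0}\qquad(\varphi\geq0).
\end{equation}

We use two results on the shape law. First, let $\mathcal P$ be the algebra of
polynomials in the Taylor coefficients of the normalized interior map, and put
$B_\kappa(P,P')=\int P\overline{P'}\,d\nu_\kappa^\#$. By \cite[Section~8]{Cai},
there are Virasoro operators $L_j$ on $\mathcal P$, depending affinely on
$c_\kappa=1+6(\sqrt\kappa/2+2/\sqrt\kappa)^2$, such that
\begin{equation}\label{eq:pairing}
 B_\kappa(L_jP,P')=B_\kappa(P,L_{-j}P')\qquad(|j|\geq2).
\end{equation}
By \cite[Lemma~8.3]{Cai}, for each $\kappa\leq4$ a sesquilinear form satisfying
\eqref{eq:pairing} is determined by its value at $(1,1)$.

Second, let $r$ be the conformal radius of the interior at $0$. The electrical
thickness formula of \cite{ACSW} states that, for $0<\kappa\leq4$ and
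$\lambda\leq0$,
\begin{equation}\label{eq:thickness}
 \int r^{-\lambda}\,d\nu_\kappa^\#
 =\frac{S(1-\kappa/4)}{S\bigl(\sqrt{(1-\kappa/4)^2+\lambda\kappa/2}\bigr)},
 \qquad S(x)=\frac{\sin\pi x}{\pi x}.
\end{equation}
Thus the law of $r$ is continuous in $\kappa$.

\begin{lemma}\label{lem:continuity}
As $\kappa\uparrow4$, the law of $A$ under $\nu_\kappa^\#$ converges to its law
under $\nu_4^\#$.
\end{lemma}

\begin{proof}
Let $g(\zeta)=\zeta+\sum_{j\geq0}b_j\zeta^{-j}$ be the exterior map. Let $F$ be
the interior map, with $F(0)=0$ and $F'(0)=r$. Both range over normal families.
Given a sequence $\kappa_i\uparrow4$, pass to a subsequence and a coupling in
which $(g_i,F_i)\to(g,F)$ locally uniformly, almost surely.

By inversion invariance of $\mu$, the function $1/g_i(1/\zeta)$ has the law of
the normalized interior map. The polynomials in $\mathcal P$ are continuous on
the compact class of normalized univalent functions. Hence the moments of
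$1/g(1/\zeta)$ satisfy \eqref{eq:pairing} at $\kappa=4$, and they equal $B_4$ by
uniqueness. The Stone--Weierstrass theorem shows that $g$ is the exterior map
of a Jordan loop $\eta$ with law $\nu_4^\#$.

By \eqref{eq:thickness}, $F'(0)$ has the same law as $r(\eta)$. In particular
$F$ is univalent. Hurwitz's theorem shows that $F$ and $g$ have disjoint images,
so $F(\D)\subset O_\eta$ and $F'(0)\leq r(\eta)$. The equality of laws forces
$F'(0)=r(\eta)$, and therefore $F(\D)=O_\eta$. Apply Fatou's lemma to the two
expressions
\[
 A=\int_\D|F'|^2=\pi\Bigl(1-\sum_{j\geq1}j|b_j|^2\Bigr).
\]
The first gives $\liminf A(\eta_i)\geq A(\eta)$, and the second gives
$\limsup A(\eta_i)\leq A(\eta)$.
\end{proof}

\subsection{Loops of small area}

For $\kappa<4$, write $\bar\nu_\kappa=\nu_0/|\nu_0|$.

\begin{lemma}\label{lem:thin}
We have
$\displaystyle\lim_{\varepsilon\downarrow0}\limsup_{\kappa\uparrow4}
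\bar\nu_\kappa\{A<\varepsilon\}=0$.
\end{lemma}

\begin{proof}
Let $\tilde h$ be $h$ minus its mean on $\{|x|=4\}$. On $4\D$ its covariance is
$\log(4/|x-x'|)$. Let $M_\gamma$ be its quantum area measure. By \cite{APS},
the area measure of a zero-boundary field, divided by $2-\gamma$, converges in
probability as $\gamma\uparrow2$. On $4\D$ the field $\tilde h$ differs from a
zero-boundary field by a harmonic function. Hence $M_\gamma(3\D)/(2-\gamma)$ is
tight as $\gamma\uparrow2$.

Let $O\subset2\D$ be a deterministic open set of area at most $\varepsilon$.
For $|x|\leq1$, the variable $M_\gamma(O+x)$ has the law of $M_\gamma(O)$. Also,
\[
 \frac1\pi\int_\D M_\gamma(O+x)\,dx\leq\frac\varepsilon\pi M_\gamma(3\D).
\]
For $\delta>0$, concavity of $u\mapsto1\wedge u$ therefore gives
\[
 \E\Bigl[1\wedge\frac{M_\gamma(O)}{\delta(2-\gamma)}\Bigr]
 \leq\E\Bigl[1\wedge\frac{\varepsilon M_\gamma(3\D)}{\pi\delta(2-\gamma)}\Bigr].
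\]
The right side does not depend on $O$, and it tends to zero when
$\gamma\uparrow2$ and then $\varepsilon\downarrow0$.

A sample of $\bar\nu_\kappa$ lies in $2\overline\D$. Given $\eta$, the variable
$\Aq_0$ has the law of $e^{-\gamma(\tilde h,\sigma)}M_\gamma(O_\eta)$, and
$(\tilde h,\sigma)$ is centered Gaussian with variance $\log4$. Thus, for every
$\delta>0$, there is $\varepsilon>0$ such that, for all $\gamma$ close to $2$,
\[
 \Prob\bigl(\Aq_0\leq\delta(2-\gamma)\bigm|\eta\bigr)\geq\tfrac12
 \quad\text{on }\{A<\varepsilon\}.
\]
On the other hand, \eqref{eq:area-law} shows that $\Aq_0/(2-\gamma)$ converges
in law to $\pi\mathsf G_3^{-2}\mathsf G_1^{-1}$, with independent factors.
Consequently,
\[
 \limsup_{\kappa\uparrow4}\bar\nu_\kappa\{A<\varepsilon\}
 \leq2\,\Prob(\pi\mathsf G_3^{-2}\mathsf G_1^{-1}\leq\delta).
\]
The right side tends to zero with $\delta$.
\end{proof}

\subsection{Final proof of Theorem~\ref{thm:loop}}

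For $\kappa\ne4$, Proposition~\ref{prop:area} and \eqref{eq:nu0} give
$\E_\nu[\capa^2]<\infty$ and the second identity in \eqref{eq:two-ratios}. For
$\kappa<4$, equation~\eqref{eq:shape} then gives
\[
 \int A^{-1}\,d\nu_\kappa^\#=\frac{1+\kappa/4}\pi,\qquad
 \int_{\{A<\varepsilon\}}A^{-1}\,d\nu_\kappa^\#
 =\frac{1+\kappa/4}\pi\,\bar\nu_\kappa\{A<\varepsilon\}.
\]
By Lemma~\ref{lem:thin}, $A^{-1}$ is uniformly integrable along any sequence
$\kappa\uparrow4$. Lemma~\ref{lem:continuity} therefore gives
$\int A^{-1}d\nu_4^\#=2/\pi$. By \eqref{eq:shape} and \eqref{eq:nu0}, finiteness
and the area identity also hold at $\kappa=4$.

Proposition~\ref{prop:gyration} now applies for every $\kappa\in(0,8)$, with
$d=1+\kappa/8$, and gives the first identity in \eqref{eq:two-ratios}. Dividing
the two identities proves \eqref{eq:cardy}.\qed

\begin{remark}\label{rem:brownian}
The Brownian loop measure, with occupation time as its length measure, is an
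ensemble with $d=2$. A planar Brownian loop of unit duration has
$\E[R_g^2]=1/6$, so Proposition~\ref{prop:gyration} gives $\E[\capa^2]=1/3$. The
outer boundaries of Brownian loops are distributed as a multiple of the
SLE$_{8/3}$ loop measure \cite{Werner,Zhan}. By \eqref{eq:shape}, the ratio
$\E[A]/\E[\capa^2]$ depends only on the shape law, and not on the notion of
length. It therefore equals $3\pi/5$, and the mean filled area is $\pi/5$, in
agreement with \cite{GT}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ACSW} M.~Ang, G.~Cai, X.~Sun and B.~Wu, SLE loop measure and Liouville
quantum gravity, arXiv:2409.16547.
\bibitem{AG} M.~Ang and E.~Gwynne, Liouville quantum gravity surfaces with
boundary as matings of trees, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}
57 (2021).
\bibitem{AHS1} M.~Ang, N.~Holden and X.~Sun, The SLE loop via conformal welding
of quantum disks, \emph{Electron. J. Probab.} 28 (2023).
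\bibitem{AHS2} M.~Ang, N.~Holden and X.~Sun, Integrability of SLE via conformal
welding of random surfaces, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{ARS} M.~Ang, G.~Remy and X.~Sun, FZZ formula of boundary Liouville CFT
via conformal welding, \emph{J. Eur. Math. Soc.} 27 (2025).
\bibitem{APS} J.~Aru, E.~Powell and A.~Sep\'ulveda, Critical Liouville measure
as a limit of subcritical measures, \emph{Electron. Commun. Probab.} 24 (2019).
\bibitem{BJloops} G.~Baverez and A.~Jego, The CFT of SLE loop measures and the
Kontsevich--Suhov conjecture, arXiv:2407.09080.
\bibitem{BJwelding} G.~Baverez and A.~Jego, Conformal welding and the
matter--Liouville--ghost factorisation, arXiv:2502.17076.
\bibitem{BS} I.~Benjamini and O.~Schramm, Percolation in the hyperbolic plane,
\emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{Cai} C.~Cai, The canonical SLE-reversible Weil--Petersson response
diffusion, arXiv:2610.00407.
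\bibitem{CPS} S.~Caracciolo, A.~Pelissetto and A.~D. Sokal, Universal distance
ratios for two-dimensional self-avoiding walks: corrected conformal-invariance
predictions, \emph{J. Phys. A} 23 (1990).
\bibitem{Cardy1} J.~Cardy, Mean area of self-avoiding loops, \emph{Phys. Rev.
Lett.} 72 (1994).
\bibitem{Cardy2} J.~Cardy, Geometrical properties of loops and cluster
boundaries, Les Houches lectures (1994), arXiv:cond-mat/9409094.
\bibitem{CS} J.~Cardy and H.~Saleur, Universal distance ratios for
two-dimensional polymers, \emph{J. Phys. A} 22 (1989).
\bibitem{Chaumont} L.~Chaumont, Excursion normalis\'ee, m\'eandre et pont pour
les processus de L\'evy stables, \emph{Bull. Sci. Math.} 121 (1997).
\bibitem{Clisby} N.~Clisby, Accurate estimate of the critical exponent $\nu$ for
self-avoiding walks via a fast implementation of the pivot algorithm,
\emph{Phys. Rev. Lett.} 104 (2010).
\bibitem{GT} C.~Garban and J.~A. Trujillo Ferreras, The expected area of the
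filled planar Brownian loop is $\pi/5$, \emph{Comm. Math. Phys.} 264 (2006).
\bibitem{Kennedy} T.~Kennedy, Transforming fixed-length self-avoiding walks into
radial SLE$_{8/3}$, \emph{J. Stat. Phys.} 146 (2012).
\bibitem{Lawler} G.~F. Lawler, \emph{Conformally Invariant Processes in the
Plane}, Amer. Math. Soc., 2005.
\bibitem{LR} G.~F. Lawler and M.~A. Rezaei, Minkowski content and natural
parameterization for the Schramm--Loewner evolution, \emph{Ann. Probab.} 43
(2015).
\bibitem{LSW} G.~F. Lawler, O.~Schramm and W.~Werner, On the scaling limit of
planar self-avoiding walk, \emph{Proc. Sympos. Pure Math.} 72 (2004).
\bibitem{MZ} B.~Mackey and D.~Zhan, Multipoint estimates for radial and
whole-plane SLE, \emph{J. Stat. Phys.} 175 (2019).
\bibitem{Remy} G.~Remy, The Fyodorov--Bouchaud formula and Liouville conformal
field theory, \emph{Duke Math. J.} 169 (2020).
\bibitem{Werner} W.~Werner, The conformally invariant measure on self-avoiding
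loops, \emph{J. Amer. Math. Soc.} 21 (2008).
\bibitem{Zhan} D.~Zhan, SLE loop measures, \emph{Probab. Theory Related Fields}
179 (2021).
\bibitem{Zolotarev} V.~M. Zolotarev, \emph{One-dimensional Stable
Distributions}, Amer. Math. Soc., 1986.
\end{thebibliography}
\end{document}
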